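\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{constr}[thm]{Construction}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maincor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Arf}{Arf}
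\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}

\title[]{The Birman--Craggs maps and the second rational homology of the genus 3 Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the second rational homology of the Torelli group of a closed surface of genus $3$. It has dimension $1346$, it is spanned by abelian cycles, and it is a sum of five irreducible representations of $\Sp_6(\Z)$. Two of the five are not algebraic. They are governed by the Birman--Craggs maps and by Arf invariants of odd spin structures, and we detect them using theta constants and bitangents of plane quartics. This solves the rational form of a problem of Gaifullin, and gives a negative answer to his question on algebraicity. It also determines the second cohomology of the level $2$ congruence subgroup in genus $3$, with coefficients in any algebraic representation.
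\end{abstract}

\section{Introduction}

\subsection*{Background}
Write $\Mod_g$ for the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g$. The \emph{Torelli group} $\I_g$ consists of the mapping classes acting trivially on $H_1(\Sigma_g;\Z)$, and its homology groups are modules over $\Sp_{2g}(\Z)$. Such a module is \emph{algebraic} if it comes from a rational representation of the algebraic group $\Sp_{2g}$.

For $g\geq 3$, Johnson showed that $H_1(\I_g;\Q)$ is algebraic, and that the torsion in $H_1(\I_g;\Z)$ is detected by the \emph{Birman--Craggs maps} $\mu_q:\I_g\to\Z/2$ \cite{BC78,Joh85}. These come from Rochlin invariants of homology spheres, and are indexed by the quadratic forms $q$ on $H_1(\Sigma_g;\Z/2)$ of Arf invariant zero. On a separating twist, $\mu_q$ is the Arf invariant of the restriction of $q$ to either side of the curve \cite{Joh80}. Sato found similar maps on the level $2$ subgroup $\Mod_g[2]$ \cite{Sat10}, and Lewis related the two families by means of surgery diagrams \cite{Lew22}. Throughout this work, quadratic forms account only for torsion.

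The second homology took much longer. Minahan and Putman proved that $H_2(\I_g;\Q)$ is finite dimensional for $g\geq5$ and algebraic for $g\geq 6$ \cite{MP25}. Together with work of Hain and of Kupers and Randal-Williams, this determines it in large genus \cite{Hai97,KRW20,Put26}. Gaifullin then proved that $H_k(\I_g;\Q)$ is finite dimensional and algebraic whenever $k\leq g-2$ \cite{Gai26a}.

Our subject is genus $3$, the first case outside this range. Contrary to the prevailing expectation, Gaifullin recently showed that $H_2(\I_3;\Z)$ is finitely generated \cite{Gai26b}. He names the computation of this group, or at least of $H_2(\I_3;\Q)$, as the main remaining problem. He also asks whether $H_2(\I_3;\Q)$ is algebraic, and asks for the minimal polynomial of a transvection acting on it \cite[\S1.6]{Gai26b}. We settle these three questions about $H_2(\I_3;\Q)$. We do not determine the torsion in $H_2(\I_3;\Z)$.

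\subsection*{Outline and main results}
Let $H=H_1(\Sigma_3;\Z)$. Write $\V_\lambda$ for the irreducible algebraic representation of $\Sp_6$ with highest weight $\lambda$, so that $\V_1=H\otimes\Q$ and $\V_{111}=H_1(\I_3;\Q)$. Let $\cQ^+$ be the set of $36$ even quadratic forms on $H/2H$, and $\cQ^-$ the set of $28$ odd ones. Let $\bE\subset\Q[\cQ^+]$ and $\bO\subset\Q[\cQ^-]$ be the subspaces on which the coefficients sum to zero. They are absolutely irreducible representations of $\Sp_6(\F_2)$, of dimensions $35$ and $27$.

A \emph{plane} is a rank $2$ subgroup $P\subset H$ on which the intersection form is unimodular. Put $\omega_P=a\wedge b$ for a symplectic basis $a,b$ of $P$. A plane $P$ and a class $c\in P^\perp$ determine an abelian cycle $A(P,c)\in H_2(\I_3;\Q)$, built from a twist around a handle and a push of that handle along $c$; see Section \ref{s:overview}. We prove the following.

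\begin{theorem*}
There is an isomorphism of $\Sp_6(\Z)$--modules
\[
H_2(\I_3;\Q)\cong \V_{331}\oplus\V_{21}\oplus\V_{111}\oplus(\bE\otimes\V_{111})\oplus(\bO\otimes\V_1).
\]
The summands have dimensions $616$, $64$, $14$, $490$ and $162$, and the cycles $A(P,c)$ span $H_2(\I_3;\Q)$. The projections onto $\V_{111}\oplus(\bE\otimes\V_{111})=\Q[\cQ^+]\otimes\V_{111}$ and onto $\bO\otimes\V_1$ may be normalised to send $A(P,c)$ to
\[
\sum_{q\in\cQ^+}\Arf(q|_P)\,[q]\otimes(\omega_P\wedge c)
\qquad\text{and}\qquad
\sum_{q\in\cQ^-}\Big(\Arf(q|_P)-\frac5{14}\Big)[q]\otimes c,
\]
where $\Arf(q|_P)\in\{0,1\}$ is read as an integer.
\end{theorem*}

Section \ref{s:overview} collects what we need about abelian cycles, including two theorems from \cite{Gai26b} on which our proof depends. In Section \ref{s:lefschetz} we obtain a relation among the $A(P,c)$ from the Lefschetz fixed point formula, and deduce that only level $2$ can occur. In Section \ref{s:compact} we show that a class in $H^2(\Mod_3)$, evaluated on abelian cycles, gives an eigenvector of an averaging operator with eigenvalue $2/5$. This equation has exactly four solutions. Section \ref{s:weights} uses weights to show that abelian cycles detect every class. Section \ref{s:constructions} constructs all five summands, and Section \ref{s:proof} concludes.

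Several ingredients have earlier sources. Hain proved that $-1\in\Sp_6(\Z)$ acts on $H_2(\I_3;\Q)$ by $-1$ \cite{Hai02}. The three algebraic summands correspond to cubic relations in the Malcev Lie algebra of $\I_3$, which Hain studied in \cite{Hai97,Hai20}; we include a short derivation. Kabanov first used intersection cohomology of the Satake compactification to control weights in degree two \cite{Kab98}. The link between Rochlin invariants and theta constants is due to Lee, Miller and Weintraub \cite{LMW88}. The new points are the upper bound and the two non-algebraic summands.

\subsection*{Applications to the Birman--Craggs maps and the level 2 subgroup}
For even $q$, the number $\Arf(q|_P)$ is the value of $\mu_q$ on the twist around the handle. So the Theorem shows that in genus $3$ the Birman--Craggs maps reappear in \emph{rational} homology, multiplied by the Johnson homomorphism.

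\begin{maincor}\label{cor1}
The representation $H_2(\I_3;\Q)$ is not algebraic. The transvection along a primitive class acts on it with minimal polynomial $(t-1)^4(t+1)^2$, and this polynomial annihilates every transvection.
\end{maincor}

By \cite{Gai26a}, genus $3$ is the only genus in which algebraicity fails in degree two.

\begin{maincor}\label{cor2}
Let $\Gamma<\Mod_3$ be a finite index subgroup containing $\I_3$, and let $n^\pm$ be the number of its orbits on $\cQ^\pm$. Then
\[
\dim H^2(\Gamma;\V_\lambda)=
\begin{cases}
1,&\lambda=0,\ (2,1)\text{ or }(3,3,1),\\
n^+-1,&\lambda=(1,1,1),\\
n^--1,&\lambda=(1),\\
0,&\text{otherwise.}
\end{cases}
\]
In particular, $H^2(\Mod_3[2];\V_{111})$ has dimension $35$ and $H^2(\Mod_3[2];\V_1)$ has dimension $27$.
\end{maincor}

The case $\lambda=0$ is the genus $3$ analogue of Putman's theorem for $g\geq5$ \cite{Put12}.

\section{Overview of abelian cycles in genus 3}\label{s:overview}

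In this section, we fix notation and recall the results that we use. Write $\Mod=\Mod_3$, $\I=\I_3$, $\Sp=\Sp(H)$ and $N=H_2(\I;\Q)$. Let $\omega\in\Lambda^2H$ be the symplectic element and $U=\Lambda^3H_\Q/(\omega\wedge H_\Q)=\V_{111}$. The Johnson homomorphism $\tau$ identifies $H_1(\I;\Q)$ with $U$. Coefficient modules are finite dimensional and complex unless we say otherwise, and moduli spaces are stacks.

\subsection{Representations}
We use three standard facts.
\begin{enumerate}
\item[(R1)] Every $\Sp$--module is a direct sum of irreducible modules $F\otimes\V_\lambda$, where $F$ factors through a finite group \cite[\S16]{BMS67}.
\item[(R2)] For $k\leq2$ and every $\Sp$--module $M$, we have $H^k(\Sp;M)=H^k(\Sp;\C)\otimes M^{\Sp}$. The groups $H^k(\Sp;\C)$ have dimensions $1,0,1$ for $k=0,1,2$. This is Borel's theorem \cite{Bor81}, in the range given in \cite{Tsh19}, applied to finite index subgroups.
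\item[(R3)] $H^1(\Sp_4(\Z);V)=0$ for every algebraic representation $V$ \cite{Rag67}.
\end{enumerate}
Call an $\Sp$--module \emph{odd} if $-1\in\Sp$ acts on it by $-1$. A module on which a central element acts by $-1$ has no cohomology. Neither does a sheaf on a stack, if every point has an automorphism acting by $-1$ on the stalk. We refer to these two statements as \emph{parity}.

\subsection{Torelli space}
Let $\T$ be the quotient of Teichm\"uller space by $\I$. It is a complex manifold and a $K(\I,1)$. The element $-1\in\Sp$ acts on it as an involution $\iota$, whose fixed set is the smooth divisor of hyperelliptic curves. Let $\T^\circ$ be the complement of this divisor.

\begin{lemma}\label{l:odd}
The module $N$ is odd \cite{Hai02}. Restriction identifies $H^2(\T;\Q)$ with the $(-1)$--eigenspace of $\iota$ on $H^2(\T^\circ;\Q)$.
\end{lemma}
\begin{proof}
The period map identifies $\T/\iota$ with the complement in Siegel space of the locus of products. This locus has complex codimension $2$, so $H_2(\T/\iota;\Q)=0$. For the second claim, $\iota$ acts trivially on $H^*(\T,\T^\circ;\Q)$ by the Thom isomorphism.
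\end{proof}

\subsection{Abelian cycles}
Given a plane $P$, choose a curve $\delta$ bounding a one-holed torus with homology $P$. It is unique up to the action of $\I$. Let $S$ be the complementary subsurface of genus $2$, and $\I(S)$ its Torelli group. The twist $T_\delta$ is central in $\I(S)$, so $g\mapsto[T_\delta\times g]$ is a homomorphism $\I(S)\to N$. Here $[g'\times g]$ denotes the class of the torus given by two commuting elements.

This homomorphism kills separating twists. Indeed, two disjoint separating curves are preserved by a hyperelliptic involution, so the corresponding torus is fixed by $-1$ and vanishes by Lemma \ref{l:odd}.

The group $\I_2$ is generated by separating twists \cite{Pow78}. Hence $\I(S)$ is generated by separating twists and by the subgroup $\pi_1(U\Sigma_2)$ of pushes of $\partial S$, where $U\Sigma_2$ is the unit tangent bundle. The Johnson homomorphism gives a homomorphism $c:\I(S)\to P^\perp$ which kills separating twists and sends the push along a loop to the class of that loop. It satisfies $\tau(g)=\pm\,\omega_P\wedge c(g)$, with a universal sign. We may therefore define $A(P,c)\in N$, linear in $c\in P^\perp$, by
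\[
A(P,c(g))=[T_\delta\times g].
\]
Then $\gamma A(P,c)=A(\gamma P,\gamma c)$ for $\gamma\in\Sp$. Let $N_A\subset N$ be the span of these classes. It is the rational span of the standard abelian cycles of \cite[\S1.3]{Gai26b}.

\begin{thm}[Gaifullin {\cite[\S\S1.1, 1.5]{Gai26b}}]\label{t:gai}
The space $N$ is finite dimensional, and $(t-1)^6N\subset N_A$ for every transvection $t$.
\end{thm}

\begin{lemma}\label{l:extend}
Let $M$ be irreducible and odd. The restriction map $H^2(\Mod;M)\to\Hom_{\Sp}(N,M)$ is onto, unless $M=\V_{111}$. In that case its image has codimension at most one.
\end{lemma}
\begin{proof}
In the Hochschild--Serre spectral sequence, the differentials leaving $\Hom_{\Sp}(N,M)$ land in $H^2(\Sp;\Hom(U,M))$ and in a quotient of $H^3(\Sp;M)$. The second group vanishes by parity. By (R2), the first has dimension one if $M=\V_{111}$, and vanishes otherwise.
\end{proof}

Fix an orthogonal splitting $H=P_1\oplus P_2\oplus P_3$ into planes, and let $G=\SL_2(\Z)\times\Sp_4(\Z)$ be the stabiliser of $P_1$. Let $\Phi(M)$ be the space of $\Sp$--equivariant functions $\varphi(P,c)\in M$ that are linear in $c\in P^\perp$. Since $\Sp$ is transitive on planes, $\Phi(M)=\Hom_G(P_1^\perp,M)$. Evaluation on abelian cycles gives maps
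\[
H^2(\Mod;M)\to\Hom_{\Sp}(N,M)\to\Phi(M),
\]
and we write $\varphi_x$ for the image of $x\in H^2(\Mod;M)$.

\begin{lemma}\label{l:branch}
We have $\Phi(F\otimes\V_\lambda)=F^G\otimes\Phi(\V_\lambda)$. The space $\Phi(\V_\lambda)$ has dimension one if $\lambda=(k+1,k,0)$ with $k\geq0$, or $\lambda=(k,k,1)$ with $k\geq1$. It is zero for all other $\lambda$.
\end{lemma}
\begin{proof}
The first claim holds because finite index subgroups of $G$ are Zariski dense in $\SL_2\times\Sp_4$. For the second we use the branching rule of \cite{WY09}. The standard representation of $\Sp_4$ occurs in $\V_\lambda$ only if $\lambda_1\geq1\geq\lambda_3$. Its multiplicity space is then the $\SL_2$--module $\bigotimes_{i=1}^3\Sym^{y_{2i-1}-y_{2i}}$, where $y_1\geq\dots\geq y_6$ is the rearrangement of $(\lambda_1,\lambda_2,\lambda_3,1,0,0)$. This module has invariants exactly in the listed cases, and they form a line.
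\end{proof}

So every element of $\Phi(F\otimes\V_\lambda)$ has the form $f(P)\otimes\varphi_\lambda(P,c)$. Here $f$ is an equivariant $F$--valued function on planes, and $\varphi_\lambda$ spans $\Phi(\V_\lambda)$.

\section{A relation from the Lefschetz formula}\label{s:lefschetz}

In this section, we find a relation in $N$ and use it to show that the finite part of any quotient of $N$ has level $2$.

Fix $a,b\in H$ with $a\cdot b=1$, and put $H'=\langle a,b\rangle^\perp$. For $v\in H'$, let $E_v\in\Sp$ fix $a$, send $b$ to $b+v$, and send $c\in H'$ to $c-(c\cdot v)a$. The planes containing $a$ are the $P_v=\langle a,b+v\rangle$. Put $A_v(c)=A(P_v,E_vc)$ for $c\in H'$, so that $E_wA_v(c)=A_{v+w}(c)$. We write $e^v$ for the element of $\Z[H']$ given by $v$.

\begin{prop}\label{p:relation}
Let $x,y$ be a basis of a Lagrangian direct summand of $H'$, and write
\[
(2-e^x-e^{-x})(2-e^y-e^{-y})=\sum_v n_ve^v.
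\]
Then $\sum_vn_vA_{w+v}(v)=0$ for all $w\in H'$.
\end{prop}
\begin{proof}
Cut $\Sigma_3$ along a curve in the class $a$, and collapse the two new boundary circles to points $p,p'$. This gives a closed surface $C$ of genus $2$, with $H_1(C)=H'$ and $H_1(C,\{p,p'\})=H/\Z a$. Let $J$ be the group of pure mapping classes of $(C,p,p')$ that act trivially on $H/\Z a$. The lifts to $\Sigma_3$ of an element of $J$ differ by twists about the cutting curve, and exactly one of them lies in $\I$. This defines a homomorphism $J\to\I$. An arc from $p$ to $p'$ in the class $b+v$ has a neighbourhood whose boundary cuts off the plane $P_v$.

Let $f$ be a product of twists of $C$ about separating curves that avoid a point $z_0$. Perturb $f$, keeping $z_0$ fixed, so that all fixed points are nondegenerate. Let $\tilde f$ be the lift to the maximal abelian cover that fixes the points over $z_0$. It translates the points over a fixed point $z$ by some $v_z\in H'$.

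Let $X$ be the mapping torus of $f$, and let $\phi:X\to X$ be the time one map of the suspension flow. Remove from $X$ tubular neighbourhoods of the orbits of the fixed points, and call the result $X^\circ$. The pullback of the bundle $X\to S^1$ to $X^\circ$ has two disjoint sections, given by the identity and by $\phi$.

We claim that its monodromy lies in $J$. Transport along a loop $\gamma$ changes the class of an arc from $p$ to $p'$ by an element of $H_1(C)$, whose image in $H_1(X)$ is $\pm(\phi_*[\gamma]-[\gamma])$. This is zero because $\phi$ is homotopic to the identity. As $H_1(C)\to H_1(X)$ is injective, the claim follows. We obtain a homomorphism $\pi_1(X^\circ)\to\I$, and the boundary tori of $X^\circ$ sum to zero in $N$.

Consider the torus at a fixed point $z$. Its meridian makes the two points circle each other $\ind(z)$ times. So it maps to $T_\delta^{\pm\ind(z)}$, where $\delta$ surrounds the short arc between them. Its longitude maps to an element $g_z\in\I(S)$, which represents $f^{\pm1}$ with marked point $z$.

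Choose a path $\beta$ from $z_0$ to $z$. The loop formed by $\beta$ and $f(\beta)$ has class $\pm v_z$. Transporting the short arc back along $\beta$ shows that $\delta$ cuts off the plane $P_{w\pm v_z}$, with $w$ independent of $z$. The mapping classes $g_z$ and $g_{z_0}$ differ by the push along the same loop, and $c(g_{z_0})=0$ by the choice of $f$. Hence $c(g_z)\equiv\pm v_z$ modulo $a$. All these signs are independent of $z$, so
\begin{equation}\label{e:fixed}
\sum_z\ind(z)\,A_{w\pm v_z}(v_z)=0.
\end{equation}
Applying the maps $E_v$, we get \eqref{e:fixed} for every $w$.

By the Lefschetz formula for $\tilde f$ \cite{Jia83}, the sum $\sum_z\ind(z)e^{v_z}$ is the alternating trace of $\tilde f$ on the cellular chain complex $\Z[H']\to\Z[H']^4\to\Z[H']$ of the cover. Take $f=T_\gamma T_{\gamma'}$. Each twist acts trivially in degrees $0$ and $2$. In degree $1$ it acts as a transvection for the $\Z[H']$--valued intersection pairing $\langle\ ,\ \rangle$. So the alternating trace is $-2+\langle\gamma,\gamma'\rangle\overline{\langle\gamma,\gamma'\rangle}$, where $\overline{e^v}=e^{-v}$; compare \cite{Suz05}.

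Now cut $C$ along disjoint curves in the classes $x,y$, to get a sphere with four holes $x^\pm,y^\pm$. Let $\gamma$ surround $x^+$, $x^-$ and an arc joining them. Let $\gamma'$ be the same, with the arc pulled once around $y^+$. The two curves meet in four points, and $\langle\gamma,\gamma'\rangle$ is a unit times $(1-e^x)(1-e^y)$. Thus $\sum_z\ind(z)e^{v_z}=-2+\sum_vn_ve^v$. Since $A_w(0)=0$ and $n_v=n_{-v}$, equation \eqref{e:fixed} is the required relation.
\end{proof}

\begin{prop}\label{p:level2}
Let $M=F\otimes\V_\lambda$ be irreducible, and suppose that an equivariant map $N\to M$ is nonzero on $N_A$. Then $F$ factors through $\Sp_6(\F_2)$.
\end{prop}
\begin{proof}
Let the map send $A(P,c)$ to $f(P)\otimes\varphi_\lambda(P,c)$. The function $v\mapsto f(P_v)$ is periodic, so $f(P_v)=\sum_\chi\chi(v)f_\chi$ for finitely many characters $\chi$ of $H'$ of finite order. The function $Q(v,c)=E_v\varphi_\lambda(P_0,c)$ is nonzero, polynomial in $v$ and linear in $c\in H'$. Let $Q_0$ be its part of top degree in $v$.

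Distinct characters are linearly independent over the polynomials. So if $f_\chi\neq0$, Proposition \ref{p:relation} gives $\sum_vn_v\chi(v)Q(w+v,v)=0$ for all $w$. The terms of top degree in $w$ give $Q_0(w,u)=0$, where
\begin{align*}
u=\sum_vn_v\chi(v)v={}&(\chi(x)^{-1}-\chi(x))(2-\chi(y)-\chi(y)^{-1})\,x\\
&+(\chi(y)^{-1}-\chi(y))(2-\chi(x)-\chi(x)^{-1})\,y .
\end{align*}
Suppose that $\chi$ has order $m\geq3$. We can choose $x,y$ so that $\chi(x)=\chi(y)$ is a primitive $m$th root of unity, and then $u\neq0$. Replacing $x,y$ by $\gamma x,\gamma y$, with $\gamma$ in the level $m$ subgroup of $\Sp(H')$, replaces $u$ by $\gamma u$. These vectors span $H'\otimes\C$, so $Q_0=0$, a contradiction. Hence $f(P_{2v})=f(P_0)$ for all $v$, and for every choice of $a,b$.

Given a plane $P$ and $z\in H$, write $z=na+z'$ with $a\in P$ primitive and $z'\in P^\perp$. The square of the transvection $t_z$ sends $P=P_0$ to $P_{\pm2nz'}$, so it fixes $f(P)$. The vectors $f(P)$ span $F$. The squares of transvections generate the level $2$ subgroup of $\Sp$ \cite{Mum83a}, and the result follows.
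\end{proof}

\section{A relation from curves of compact type}\label{s:compact}

In this section, we define an operator $K$ on $\Phi(M)$, show that $K\varphi_x=\frac25\varphi_x$, and solve this equation. Throughout, $M$ is irreducible and odd.

For $\varphi\in\Phi(M)$, define a linear map $\varphi^\sharp:P_1^\perp\to M$ by
\[
\varphi^\sharp(c_2+c_3)=-\varphi(P_3,c_2)-\varphi(P_2,c_3),\qquad c_i\in P_i .
\]
The $G$--module $\Hom(P_1^\perp,M)$ is semisimple. We define $K\varphi\in\Phi(M)$ to be the $G$--invariant component of $\varphi^\sharp$.

\subsection{Residues}
The module $M$ defines a local system on the moduli space $\M=\M_3^{\ct}$ of curves of compact type. The boundary divisor $\M\setminus\M_3$ is normalised by the gluing map
\[
\xi:\Delta=\M_{1,1}\times\M_{2,1}^{\ct}\to\M .
\]
Forgetting the last marked point gives a family $\rho:\Delta\to B=\M_{1,1}\times\M_2^{\ct}$ of genus $2$ curves. Since $\M_2^{\ct}=\A_2$, the stack $B$ is a classifying space for $G$. In the Leray spectral sequence of $\rho$, the rows of fibre degree $0$ and $2$ vanish by parity. Therefore
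\begin{equation}\label{e:leray}
H^k(\Delta;M)=H^{k-1}(G;\Hom(P_1^\perp,M)).
\end{equation}
In particular, $H^1(\Delta;M)=\Phi(M)$.

\begin{lemma}\label{l:residue}
Let $x\in H^2(\Mod;M)=H^2(\M_3;M)$. Then $\xi_*\varphi_x=0$ in $H^3(\M;M)$. If $\varphi_x=0$, then $x$ extends to $\M$.
\end{lemma}
\begin{proof}
The locus $Z$ of curves with at least two nodes has codimension $2$. Removing it does not change $H^2(\M;M)$, and is injective on $H^3(\M;M)$. With $\Delta^\circ=\M_{1,1}\times\M_{2,1}$, we have the Gysin sequence
\[
H^2(\M\setminus Z;M)\to H^2(\M_3;M)\to H^1(\Delta^\circ;M)\to H^3(\M\setminus Z;M).
\]
So it suffices to show that the residue of $x$ is $\pm\varphi_x|_{\Delta^\circ}$. As $H^1(G;M)=0$ by parity, a class on $\Delta^\circ$ is determined by its values on the kernel of $\pi_1(\Delta^\circ)\to G$, which is the image of $\I(S)$. On $g\in\I(S)$, both classes take the value $x([T_\delta\times g])=\varphi_x(P_1,c(g))$, up to a universal sign.
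\end{proof}

\begin{prop}\label{p:hecke}
For every $x\in H^2(\Mod;M)$, we have $K\varphi_x=\frac25\varphi_x$.
\end{prop}
\begin{proof}
Write $\varphi=\varphi_x$. The stack $D=\M_{1,1}\times\M_{1,2}^{\ct}\times\M_{1,1}$ parametrises chains $E_1-E_3-E_2$ of genus one curves. Let $\xi_i:D\to\Delta$, for $i=1,2$, cut the chain at the node on $E_i$. We have $\Delta\times_\M\Delta=\Delta\sqcup D$. Let $\psi$ be the cotangent class on $\M_{2,1}^{\ct}$; the one on $\M_{1,1}$ is rationally zero. Lemma \ref{l:residue} and the self-intersection formula \cite[Appendix A]{GP03} give
\begin{equation}\label{e:self}
0=\xi^*\xi_*\varphi=-\psi\,\varphi+\xi_{1*}\xi_2^*\varphi .
\end{equation}

Let $\h$ and $\delta_1$ be the Hodge and boundary classes of $\M_2^{\ct}$, so that $5\h=\delta_1$ \cite{Mum83b}. They are nonzero, because $\A_2$ contains complete curves. The Weierstrass divisor $W\subset\M_{2,1}^{\ct}$ has class $3\psi-\h-\delta_1$ \cite{Cuk89}. By parity, $M$ has no cohomology on $\M_{1,1}\times W$, so $[W]\varphi=0$. Thus $\psi\,\varphi=\frac25\delta_1\varphi$.

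Take $u\in H^1(\Delta;M^*)=\Phi(M^*)$, multiply \eqref{e:self} by $u$, and push forward to $H^2(B;\C)$. Write $\langle\ ,\ \rangle$ for the cup product pairing between $\Hom(P_1^\perp,M^*)$ and $\Hom(P_1^\perp,M)$. The first term contributes $-\frac25\langle u,\varphi\rangle\delta_1$.

The map $\rho\xi_1$ has fibre $E_3$, and its base is a double cover of the divisor $\delta_1$. So the second term contributes $2\delta_1\int_{E_3}\xi_1^*u\cup\xi_2^*\varphi$. Identify $H_1(E_i)$ with $P_i$. Moving the attaching point of $E_1$ along $c\in P_3$ is the same, after a translation of $E_3$, as moving the attaching point of $E_2$ along $-c$. Hence $\xi_2^*\varphi$ takes the value $-\varphi(P_2,c)$ on this loop. An element of $G$ interchanges $P_2$ and $P_3$, so twice the integral is $\langle u,\varphi^\sharp\rangle$.

We conclude that $\langle u,\varphi^\sharp\rangle=\frac25\langle u,\varphi\rangle$ for every $G$--invariant $u$. The pairing is perfect on invariants, and the result follows.
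\end{proof}

\subsection{The eigenvalues}
A finite index subgroup of $G$ acts trivially on $F$ and is Zariski dense in $\SL_2\times\Sp_4$. So taking the invariant component amounts to averaging the two tensor factors of $F\otimes\V_\lambda$ separately. This gives $K=K_F\otimes K_\lambda$. The operator $K_F$ replaces $f(P)$ by the average of $f(P')$ over the planes $P'\subset P^\perp$. The scalar $K_\lambda$ is given by the definition of $K$ with $F$ trivial.

\begin{lemma}\label{l:alg}
We have
\[
K_{(k+1,k,0)}=\frac{(-1)^{k+1}\,24}{(k+2)(k+3)(k+4)},\qquad K_{(k,k,1)}=\frac{(-1)^{k+1}\,12}{(k+2)(k+3)} .
\]
\end{lemma}
\begin{proof}
We work with complex planes. Let $\pi_P$ be the orthogonal projection onto $P$. Let $e_1,e_2,e_3$ span a Lagrangian, and put $s_{ij}(P)=\pi_Pe_i\cdot e_j$ and $s=s_{12}$. Let
\[
\eta(P,c)=s_{12}(P)\,e_3\cdot c+s_{23}(P)\,e_1\cdot c+s_{31}(P)\,e_2\cdot c,
\]
which is the pairing of $e_1\wedge e_2\wedge e_3$ with $\omega_P\wedge c$. The functions $s(P)^k\,e_1\cdot c$ and $s(P)^{k-1}\eta(P,c)$ are highest weight vectors, of weights $(k+1,k,0)$ and $(k,k,1)$. So they are matrix coefficients of the corresponding $\varphi_\lambda$. On such a function, $K$ acts by
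\[
K\varphi(P,c)=-2\,\mathrm{Avg}_{P'}\ \varphi\big(P',(1-\pi_{P'})c\big),
\]
where $P'$ runs over an orbit of any maximal compact subgroup of $\Sp(P^\perp)$.

Fix $P$ with $s(P)\neq0$. The projections $e_1',e_2'$ of $e_1,e_2$ to $P^\perp$ have $e_1'\cdot e_2'=-s(P)$, so they span a plane $L$. Write $P^\perp=L\oplus L'$ orthogonally, choose a compact subgroup $\Sp(2)$ adapted to this splitting, and use the orbit $\mathbb{HP}^1$ of $L$. For $P'$ in this orbit, the diagonal blocks of $\pi_{P'}$ are scalars $z$ and $1-z$. Here $z\in[0,1]$ is the squared norm of the first coordinate of a unit vector in $\mathbb H^2$, so it has density $6z(1-z)$. We have $s(P')=-z\,s(P)$. Averaging with $z$ fixed turns $1-\pi_{P'}$ into the scalar $1-z$ on $L$ and the scalar $z$ on $L'$.

The form $c\mapsto e_1\cdot c$ vanishes on $L'$. The first eigenvalue is therefore
\[
-2(-1)^k\int_0^1z^k(1-z)\cdot 6z(1-z)\,dz .
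\]

For the second, let $c'\in P^\perp$ be orthogonal to $P'$. Then $\omega\wedge c'=(\omega_P+\omega_{P'})\wedge c'$, and this pairs trivially with $e_1\wedge e_2\wedge e_3$. Hence $\eta(P',c')=-\eta(P,c')$. Since $e_i\cdot e_j'=-s_{ij}(P)$, the form $\eta(P,\cdot)$ vanishes on $L$. The second eigenvalue is therefore
\[
-2(-1)^k\int_0^1z^k\cdot6z(1-z)\,dz .
\]
Evaluating the integrals gives the result.
\end{proof}

\begin{lemma}\label{l:finite}
Let $F$ be an irreducible representation of $\Sp_6(\F_2)$ with $F^G\neq0$. Then $F^G$ is a line. The scalar $K_F$ equals $1$, $\frac25$, $-\frac25$ for $F=\C$, $\bE$, $\bO$ respectively, and $|K_F|<\frac25$ in all other cases.
\end{lemma}
\begin{proof}
There are $336$ planes in $\F_2^6$. The permutation representation on them is a sum of five distinct irreducibles, of dimensions $1,27,35,105,168$ \cite{Atlas}. The operator $20K_F$ is induced by the adjacency operator of the orthogonality graph on planes, which is regular of degree $20$.

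For a quadratic form $q$, put $f_q(P)=\Arf(q|_P)$. An even form on $\F_2^4$ is odd on $2$ of the $20$ planes, and an odd form is odd on $10$ of them. Hence the average of $f_q$ over the planes in $P^\perp$ is $\frac25f_q(P)+\frac1{10}$ if $q$ is even, and $-\frac25f_q(P)+\frac12$ if $q$ is odd. Differences of these functions span copies of $\bE$ and $\bO$, with the stated eigenvalues.

Let $\alpha,\beta$ be the two remaining eigenvalues of the adjacency operator. The trace of its square gives
\[
336\cdot20=20^2+(35+27)\cdot8^2+105\alpha^2+168\beta^2 .
\]
So $105\alpha^2+168\beta^2=2352$, and $|\alpha|,|\beta|<8$.
\end{proof}

\begin{prop}\label{p:list}
If $\varphi_x\neq0$ for some $x\in H^2(\Mod;M)$, then $\Phi(M)$ is a line and $M$ is one of
\[
\V_{331},\qquad\V_{21},\qquad\bE\otimes\V_{111},\qquad\bO\otimes\V_1 .
\]
\end{prop}
\begin{proof}
By Proposition \ref{p:level2}, the factor $F$ has level $2$. So $\Phi(M)$ is a line by Lemmas \ref{l:branch} and \ref{l:finite}, and $K_FK_\lambda=\frac25$ by Proposition \ref{p:hecke}. The two sequences in Lemma \ref{l:alg} decrease in absolute value, and begin
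\[
-1,\ \tfrac25,\ -\tfrac15,\dots\quad(k=0,1,2,\dots),\qquad\qquad 1,\ -\tfrac35,\ \tfrac25,\ -\tfrac27,\dots\quad(k=1,2,3,4,\dots).
\]
If $F$ is trivial, this leaves $\lambda=(2,1,0)$ and $(3,3,1)$. Otherwise $|K_F|\leq\frac25$, which forces $(K_F,K_\lambda)=\pm(\frac25,1)$.
\end{proof}

\section{Classes that vanish on abelian cycles}\label{s:weights}

In this section, we show that $\varphi_x$ determines $x$. We regard $\V_\lambda$ as a polarised variation of Hodge structure of weight $|\lambda|$ on $\M$. We use the decomposition theorem, purity and hard Lefschetz for intersection cohomology, in the setting of mixed Hodge modules \cite{Sai90}. From now on, $\h$ denotes the Hodge class in genus $3$.

\begin{lemma}\label{l:pure}
If $|\lambda|$ is odd, then $H^2(\M;\V_\lambda)$ is pure of weight $|\lambda|+2$, and multiplication by $\h$ is injective on it.
\end{lemma}
\begin{proof}
Let $A$ be the coarse moduli space of principally polarised abelian threefolds. Let $\overline A$ be its Satake compactification, whose boundary $Y$ has codimension $3$. Let $IC$ be the intersection complex of $\V_\lambda$ on $\overline A$, extended from the locus of Jacobians of curves without automorphisms, and placed generically in degree zero. Write $IH$ for its cohomology.

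The Torelli map $\M\to A$ is proper, and birational on coarse spaces. Its fibres have dimension at most one, and are finite away from the codimension $2$ locus of products. So it is semismall. The direct image of $\V_\lambda$ is then the sum of $IC|_A$ and a term whose stalk at a general product is $H^2$ of the fibre. That term vanishes by parity. Hence $H^*(\M;\V_\lambda)=IH^*(A)$.

The support conditions give $H^k_{Y'}(\overline A;IC)=0$ whenever $Y'$ is a proper closed subvariety of codimension at least $k$. Thus $IH^2(A)=IH^2(\overline A)$, which is pure of weight $|\lambda|+2$. By hard Lefschetz, $\h$ maps it injectively to $IH^4(\overline A)$, which is pure of odd weight. It remains to show that $IH^4(\overline A)\to IH^4(A)$ is injective. The kernel is a quotient of $H^4_Y(\overline A;IC)$, so it suffices to show that this group has only even weights.

By the support conditions again, $H^4_Y(\overline A;IC)$ embeds in the stalk of the fourth local cohomology sheaf at a general point of $Y$. Such a point is the Jacobian of a smooth curve $C$ of genus $2$. Let $j:\M\to\overline\M_3$ be the inclusion. By proper base change along $\overline\M_3\to\overline A$, the stalk is $H^3$ of the fibre over this point, with coefficients in $Rj_*\V_\lambda$.

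The fibre parametrises the curves obtained by identifying two points of $C$. It is the quotient of $C\times C$ by the swap and by the hyperelliptic involution $\sigma$, acting diagonally. So the stalk embeds in $H^3(C\times C;Rj_*\V_\lambda)^\sigma$.

The cohomology sheaves of $Rj_*\V_\lambda$ on $C\times C$ are the kernel and the Tate-twisted cokernel of the logarithm of monodromy, acting on the limit mixed Hodge structure. The limit of $H^1$ has constant graded pieces $\Q(0)$, $H^1(C)$, $\Q(-1)$, and $\sigma$ acts on these by $1,-1,1$. Thus $\sigma$ acts by $(-1)^w$ on the weight $w$ pieces of the coefficients. The same holds for $H^*(C\times C)$. So the $\sigma$--invariants have only even weights.
\end{proof}

\begin{prop}\label{p:vanish}
If $|\lambda|$ is odd and $\lambda_1\leq5$, then $H^2(\M;\V_\lambda)=0$.
\end{prop}
\begin{proof}
Let $x\in H^2(\M;\V_\lambda)$. By \eqref{e:leray} and (R3),
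\[
H^2(\Delta;\V_\lambda)=H^1\big(\SL_2(\Z);\Hom_{\Sp_4}(P_1^\perp,\V_\lambda)\big).
\]
The coefficients are sums of Tate twists of the symmetric powers $\Sym^m$, with $m\leq\lambda_1$. By the Eichler--Shimura theorem, the part of lowest weight $|\lambda|+2$ comes from cusp forms for $\SL_2(\Z)$ of weight $m+2\leq7$. There are none, so $\xi^*x=0$ by Lemma \ref{l:pure}. Hence $x$ is killed by the class of the boundary divisor.

By parity, $x$ is also killed by the class of the hyperelliptic divisor. On $\M$, the class $\h$ is a linear combination of these two \cite{HM82}. So $\h x=0$, and $x=0$ by Lemma \ref{l:pure}.
\end{proof}

\begin{prop}\label{p:upper}
The module $N\otimes\C$ is a direct sum of distinct modules from the list
\[
\V_{331},\qquad\V_{21},\qquad\V_{111},\qquad\bE\otimes\V_{111},\qquad\bO\otimes\V_1 .
\]
\end{prop}
\begin{proof}
By Theorem \ref{t:gai}, (R1) and Lemma \ref{l:odd}, $N\otimes\C$ is a sum of odd irreducibles. Let $M=F\otimes\V_\lambda$ be one of them, and let $x\in H^2(\Mod;M)$ restrict to a nonzero map $N\to M$.

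Suppose that $\varphi_x=0$. Then $M$ is a quotient of $(N/N_A)\otimes\C$, so $(t-1)^6M=0$ for every transvection $t$. Transvections generate $\Sp$, and a nontrivial one has a Jordan block of size $\lambda_1+1$ on $\V_\lambda$. So $F$ is trivial and $\lambda_1\leq5$. Lemma \ref{l:residue} and Proposition \ref{p:vanish} now give $x=0$, a contradiction.

Hence the image of $H^2(\Mod;M)$ in $\Hom_{\Sp}(N,M)$ embeds in $\Phi(M)$. By Proposition \ref{p:list}, this image has dimension at most one for the four modules listed there. It is zero for all others, including $\V_{111}$. The result follows from Lemma \ref{l:extend}.
\end{proof}

\section{Constructing the five summands}\label{s:constructions}

In this section, we show that each module in Proposition \ref{p:upper} is a quotient of $N$, by a map that is nonzero on $N_A$.

\subsection{Plumbing}
We represent $\pm A(P,c)$ by a torus in $\T^\circ$. Take an elliptic curve $(E,o)$ with homology $P$, and a smooth curve $C$ of genus $2$ with homology $P^\perp$. Let $z$ run around a loop in $C$ of class $c$ that avoids the Weierstrass points. Plumb $o$ to $z$, with a parameter $t$ that runs around a small circle. For small $t\neq0$, the resulting curves are not hyperelliptic.

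Use a symplectic basis adapted to $P$. Let $\eta_1,\eta_2,\eta_3$ be the normalised differentials, with $\eta_1$ belonging to $E$. We need the following standard expansions as $t\to0$, in which $j=2,3$ and $\kappa,\kappa'$ are nonzero constants \cite[Chapter III]{Fay73}, \cite{Yam80}.
\begin{enumerate}
\item[(P1)] The period matrix converges to that of $E\times J(C)$. Its $(1,j)$ entry is $\kappa t\,\eta_j(z)+O(t^2)$.
\item[(P2)] On compact subsets of $C\setminus\{z\}$, we have $\eta_1\to0$, and the $\eta_j$ converge to the normalised differentials of $C$.
\item[(P3)] On compact subsets of $E\setminus\{o\}$, with flat coordinate $u$, we have $\eta_1\to du$ and $\eta_j/t\to\kappa'\eta_j(z)(\wp(u)+\mathrm{const})\,du$.
\end{enumerate}
Let $\theta_q$ be the theta function whose characteristic is the quadratic form $q$. At $t=0$ it is the product of a theta function of $E$, of parity $\Arf(q|_P)$, and a theta function of $C$.

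\subsection{Even forms}
\begin{constr}\label{c:even}
Let $q\in\cQ^+$.
\begin{enumerate}
\item The theta constant $\theta_q(0)$ has no zeros on $\T^\circ$. It defines an $\iota$--invariant class $[\theta_q]\in H^1(\T^\circ;\Z)$. The group $\Sp$ permutes these classes, since factors of automorphy have logarithms on Siegel space.
\item The Johnson homomorphism is a class $\tau\in H^1(\T;U)$ with $\iota^*\tau=-\tau$.
\item By Lemma \ref{l:odd}, the product $[\theta_q]\cup\tau$ extends uniquely to $\T$. It defines a linear map $\Theta_q:N\to U$.
\end{enumerate}
\end{constr}

\begin{prop}\label{p:even}
Up to a universal sign, $\Theta_q(A(P,c))=\Arf(q|_P)\,\omega_P\wedge c$. Hence $\V_{111}$ and $\bE\otimes\V_{111}$ are quotients of $N$, by maps that are nonzero on $N_A$.
\end{prop}
\begin{proof}
The class $\tau$ vanishes on the $t$--circle, and takes the value $\pm\,\omega_P\wedge c$ on the $z$--loop. So we need the order of $\theta_q(0)$ at $t=0$. If $\Arf(q|_P)=0$, the limit is a product of even theta constants of $E$ and $C$, which is nonzero.

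If $\Arf(q|_P)=1$, then $\theta_q(0)$ vanishes on all block diagonal period matrices. By (P1) and the heat equation, its derivative at $t=0$ is a nonzero multiple of $\sum_j\partial_j\theta_C(0)\eta_j(z)$, for an odd theta function $\theta_C$ of $C$. This differential vanishes only at a Weierstrass point, so the order is one.

The $\Theta_q$ together give an equivariant map $N\to\Q[\cQ^+]\otimes U$. The function $q\mapsto\Arf(q|_P)$ is nonconstant and has nonzero sum, so both components of this map are nonzero on $N_A$.
\end{proof}

\subsection{Odd forms}
A point of $\T^\circ$ is a smooth plane quartic. For $q\in\cQ^-$, the differential $\ell_q=\sum_i\partial_i\theta_q(0)\eta_i$ is the equation of a bitangent, and it has divisor $2p+2p'$.

\begin{constr}\label{c:odd}
Let $q,q',q''\in\cQ^-$ be distinct.
\begin{enumerate}
\item Let $\mathcal D\to\T^\circ$ be the branched double cover given by ordering the points of contact $(p,p')$ of $\ell_q$.
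\item Distinct bitangents have no common point of contact. So we have a holomorphic function
\[
g=\frac{(\ell_{q'}/\ell_{q''})(p)}{(\ell_{q'}/\ell_{q''})(p')}:\mathcal D\to\C^*.
\]
The Abel--Jacobi image of $p-p'$ gives a map $\alpha:\mathcal D\to H_\R/H$.
\item The classes $[g]\in H^1(\mathcal D;\Z)$ and $[\alpha]\in H^1(\mathcal D;H)$ both change sign when $p$ and $p'$ are interchanged. So $[g]\cup[\alpha]$ descends to $H^2(\T^\circ;H_\Q)$.
\item The involution $\iota$ preserves $g$ and negates $\alpha$. By Lemma \ref{l:odd}, the class extends uniquely to $\T$. It defines a linear map $\Xi_{q,q',q''}:N\to H_\Q$.
\end{enumerate}
\end{constr}

\begin{prop}\label{p:odd}
The module $\bO\otimes\V_1$ is a quotient of $N$, by a map that is nonzero on $N_A$.
\end{prop}
\begin{proof}
The maps $\Xi_{q,q',q''}$ together give an equivariant map $N\to F\otimes\V_1$, where $F$ is the permutation representation on triples. By Proposition \ref{p:upper}, it suffices to show that this map is nonzero on $N_A$. Choose the triple so that
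\[
\Arf(q|_P)=\Arf(q''|_P)=0,\qquad\Arf(q'|_P)=1,\qquad q|_{P^\perp}\neq q''|_{P^\perp}.
\]

On $C$, the differential $\ell_q$ converges to a nonzero differential with a double zero at a Weierstrass point $w$. On $E$, by (P3), $\ell_q/t$ converges to $(c_1\wp+c_2)\,du$, where $c_1\neq0$ because $z\neq w$. So one point of contact $p$ converges to $w$. The other, $p'$, converges to a double zero of $c_1\wp+c_2$, which is a point of order two in $E$. Thus the plumbing torus lifts to $\mathcal D$. The class $[\alpha]$ vanishes on the $t$--circle, and takes the value $-c$ on the $z$--loop.

The differential $\ell_{q'}$ converges to zero on $C$, and to a nonzero multiple of $du$ on $E$. The differential $\ell_{q''}$ converges to zero on $E$, and on $C$ to a differential that does not vanish at $w$. Hence $\ell_{q'}/\ell_{q''}$ tends to $0$ at $p$ and to $\infty$ at $p'$, and so $g\to0$. For fixed $z$, the function $g$ is holomorphic and nonzero on a punctured $t$--disc. It therefore has winding number $m>0$ around the $t$--circle, and $\Xi_{q,q',q''}(A(P,c))=\pm mc$.
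\end{proof}

\subsection{Cubic relations}
\begin{prop}\label{p:cubic}
The modules $\V_{331}$ and $\V_{21}$ are quotients of $N$, by maps that are nonzero on $N_A$.
\end{prop}
\begin{proof}
The natural map $N\to\Lambda^2U$ is zero, because $N$ is odd. So the $2$--step nilpotent quotient of $\I$ is rationally free on $U$. Its second rational homology is the degree three part $L_3(U)\subset U^{\otimes3}$ of the free Lie algebra. We get an equivariant map $N\to L_3(U)$. For commuting elements $g'\in[\I,\I]$ and $g\in\I$, it sends $[g'\times g]$ to the bracket of their leading terms, up to sign.

Identify $U$ with the primitive part of $\Lambda^3H_\Q$. Let $a_1,b_1,a_2,b_2$ be a symplectic basis of $P^\perp$, and put $\omega'=\omega-\omega_P$. The primitive part of $2\,\omega_P\wedge c$ is $w_c=(\omega_P-\omega')\wedge c$. In $\pi_1(U\Sigma_2)$, the product of the commutators of the pushes along $a_i$ and $b_i$ is $T_\delta^{\pm2}$. So, up to a nonzero constant, $A(P,c)$ maps to
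\[
Z=\Omega\otimes w_c-w_c\otimes\Omega,\qquad\text{where }\Omega=\sum_i(w_{a_i}\otimes w_{b_i}-w_{b_i}\otimes w_{a_i}).
\]

Let $e_{\pm1},e_{\pm2},e_{\pm3}$ be a symplectic basis of weight vectors. Regard $\epsilon^\pm=e_1\wedge e_2\wedge e_{\pm3}$ as linear forms on $U$. The form $\epsilon^+\otimes\epsilon^-\otimes\epsilon^+$ has weight $(3,3,1)$, and its value on $Z$ is $2\,\Omega(\epsilon^+,\epsilon^-)\,\epsilon^+(w_c)$. Choose $P$ orthogonal to $e_{\pm3}$, with $\pi_Pe_1\cdot e_2\neq0$. Then $\epsilon^\pm(w_c)$ is a nonzero multiple of $e_{\pm3}\cdot c$, so the value is nonzero for $c=e_{-3}$. In the list of Proposition \ref{p:upper}, the only algebraic module with this weight is $\V_{331}$. So $\V_{331}$ lies in the image of $N_A$.

For $\V_{21}$, let $m:\Sym^2U\to\Sym^2H_\Q=\mathfrak{sp}(H_\Q)^*$ be the moment map for the invariant symplectic form on $U$. By equivariance under the stabiliser of $P$, we have $m(w_c,w_d)=\kappa\,cd$ for a constant $\kappa$. The vectors $w_c$ form the subspace of $U$ fixed by $\SL(P)$. The symplectic form is nondegenerate on it, so $\kappa\neq0$.

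Let $\iota_y$ denote contraction with $y\in H$. Define $\Psi:U^{\otimes3}\to H_\Q\otimes\Lambda^2H_\Q$ by applying $m$ to the first two factors, followed by
\[
yy'\otimes u\mapsto y\otimes\iota_{y'}u+y'\otimes\iota_yu .
\]
For $y,d\in P^\perp$ we have $\iota_yw_d=y\wedge d+(y\cdot d)(\omega_P-\omega')$. As $m(\Omega)=0$, this gives
\[
-\kappa^{-1}\Psi(Z)=c\otimes(5\omega_P-3\omega')+\sum_i\big(a_i\otimes(c\wedge b_i)-b_i\otimes(c\wedge a_i)\big).
\]
Now $H_\Q\otimes\Lambda^2H_\Q=\V_{21}\oplus\V_{111}\oplus\V_1\oplus\V_1$, and the summand $\V_{111}$ consists of alternating tensors. The $\V_1$ components of $\Psi(Z)$ vanish by Proposition \ref{p:upper}. The tensor $\Psi(Z)$ is not alternating, since it contains $c\otimes\omega_P$ but has no term with first factor in $P$. So its $\V_{21}$ component is nonzero.
\end{proof}

\section{Relation to the level 2 congruence subgroup}\label{s:proof}

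In this section, we prove the Theorem and deduce its consequences for $\Mod_3[2]$ and the other finite index subgroups containing $\I$.

\begin{proof}[Proof of the Theorem]
By Propositions \ref{p:upper}, \ref{p:even}, \ref{p:odd} and \ref{p:cubic}, each of the five modules occurs exactly once in $N\otimes\C$, and no others occur. They are all defined over $\Q$, so the decomposition holds for $N$. Each of the five occurs in $N_A$, so $N_A=N$. The dimensions follow from Weyl's formula.

The first projection is computed in Proposition \ref{p:even}. Exactly $10$ of the $28$ odd forms are odd on a given plane. So the second formula in the Theorem defines a nonzero element of $\Phi(\bO\otimes\V_1)$. This space is a line by Lemmas \ref{l:branch} and \ref{l:finite}, so the formula gives the projection up to scale.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A nontrivial transvection is unipotent on $\V_\lambda$, and its largest Jordan block has size $\lambda_1+1$. On $\bE$ and $\bO$, a transvection has order two if its class is nonzero modulo $2$, and acts trivially otherwise. So the largest block with eigenvalue $1$ has size $4$, and comes from $\V_{331}$. The blocks with eigenvalue $-1$ have size at most $2$, with equality for some block when the class is primitive. Transvections are unipotent on any algebraic representation, so $N$ is not algebraic.
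\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Shapiro's lemma, $H^2(\Gamma;\V_\lambda)$ is the sum of the groups $H^2(\Mod;F\otimes\V_\lambda)$. Here $F$ runs over the irreducible representations of $\Sp$ with finite image, each taken $\dim F^\Gamma$ times.

Let $M$ be irreducible, and consider the Hochschild--Serre spectral sequence for $H^2(\Mod;M)$. By (R2), $E_2^{1,1}=0$, and $E_2^{2,0}=0$ unless $M$ is trivial. For trivial $M$ we have $E_2^{0,1}=E_2^{0,2}=0$, so $H^2(\Mod;M)$ is a line. For nontrivial $M$, the group $H^2(\Mod;M)$ embeds in $\Hom_{\Sp}(N,M)$. By the Theorem, Lemma \ref{l:extend} and the proof of Proposition \ref{p:upper}, it is a line for the four modules of Proposition \ref{p:list}, and zero otherwise.

Finally, $\dim\bE^\Gamma=n^+-1$ and $\dim\bO^\Gamma=n^--1$. The level $2$ subgroup fixes every quadratic form.
\end{proof}

\end{document}
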